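\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\tot}[1]{[\![#1]\!]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Rectifiability under a linear PDE constraint]{Sharp dimension and rectifiability of measures under a linear PDE constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a measure solving a linear system of PDEs of arbitrary order cannot concentrate in lower dimension than the flat solutions of the principal part, and that its part of critical dimension is rectifiable. This proves the rectifiability conjecture of Arroyo-Rabasa, De Philippis, Hirsch and Rindler and answers a question of Rai\c t\u a on the dimension of such measures. The proof projects, instead of the measure, a positive and almost divergence-free tensor built from it.
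\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The boundary rectifiability theorem of Federer and Fleming \cite{FF} has two halves. Integer multiplicity of a current $S$ gives a lower bound for the density of $\partial S$, and the equation $\partial(\partial S)=0$ turns this bound into rectifiability. Del Nin \cite{DN} recently obtained both halves from the theory of $BV$ functions, by projecting $S$ to a space in which it is top-dimensional. The second half raises a question that makes sense for every linear equation: how small can the dimension of a measure solution be, and is its lowest-dimensional part rectifiable?

Measures carried by planes suggest an answer. Call a homogeneous polynomial $P:\R^n\to\R^N$ \emph{$\ell$-admissible} if it does not vanish identically on any linear subspace of dimension $n-\ell+1$. By the Fourier transform, this says that $P(\partial)(\Hs^{\ell-1}\res L)\neq0$ for every $(\ell-1)$-plane $L$. Our main result is that these flat solutions are the only obstruction.

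\begin{theorem}[Rectifiability]\label{thm:main}
Let $\nu$ be a positive Radon measure on an open subset of $\R^n$, let $k\ge1$, and let $p_\ba\in L^1_{\rm loc}(\nu;\R^N)$ satisfy
\begin{equation}\label{eq:pde}
\sum_{|\ba|\le k}\partial^\ba(p_\ba\nu)=0 .
\end{equation}
Let $1\le\ell\le n$, and let $G$ be the set of points $x$ at which $P_x(\xi):=\sum_{|\ba|=k}p_\ba(x)\xi^\ba$ is $\ell$-admissible. Then:
\begin{enumerate}[{\rm (i)}]
\item $\Theta^{*,\ell}(\nu,x)<\infty$ for $\nu$-a.e.\ $x\in G$. In particular $\nu\res G\ll\Hs^\ell$.
\item The restriction of $\nu$ to $G\cap\{\Theta^{*,\ell}(\nu,\cdot)>0\}$ has the form $g\Hs^\ell\res S$, with $S$ countably $\ell$-rectifiable. For $g\Hs^\ell$-a.e.\ $x\in S$, the polynomial $P_x$ vanishes on $\mathrm{Tan}(S,x)^\perp$.
\end{enumerate}
\end{theorem}

Any linear system with smooth coefficients and a measure as right-hand side can be put in the form \eqref{eq:pde}. For a constant-coefficient operator $\mathcal A$ with principal symbol $\mathbb A$, set, following \cite{ADHR},
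\[
\mathcal N^\ell:=\bigcup_{\dim W=n-\ell}\ \bigcap_{\xi\in W}\ker\mathbb A(\xi),\qquad \ell^*:=\min\{\ell:\mathcal N^\ell\neq\{0\}\}.
\]

\begin{theorem}[$\mathcal A$-free measures]\label{thm:Afree}
Let $\mu$ be a vector-valued Radon measure with $\mathcal A\mu=0$. Then $|\mu|\ll\Hs^{\ell^*}$, and $\mu\res\{\Theta^{*,\ell^*}(|\mu|,\cdot)>0\}$ is $\ell^*$-rectifiable. Moreover, if $1\le\ell\le n$ and $E$ is a purely $\ell$-unrectifiable Borel set of $\sigma$-finite $\Hs^\ell$ measure, then $\frac{d\mu}{d|\mu|}\in\mathcal N^{\ell-1}$ at $|\mu|$-a.e.\ point of $E$.
\end{theorem}

The rectifiability statement is Conjecture~1.6 in \cite{ADHR}, and the dimension bound was proposed by Rai\c t\u a \cite{Raita}; see also \cite{AW}. For homogeneous $\mathcal A$ both $\ell^*$ and $\mathcal N^{\ell-1}$ are optimal, since every $\lambda\in\mathcal N^\ell$ gives a solution $\lambda\Hs^\ell\res W^\perp$. The $\sigma$-finiteness of $E$ cannot be dropped, because a planar symmetric gradient can charge a product of two null sets \cite{LN}.

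The case $\ell=n$ is the theorem of De Philippis and Rindler \cite{DR}. The closest earlier result is due to Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}. They assume, in our notation, that $P_x$ has no nonzero root in some $\ell$-plane, and they project onto that plane. Under this assumption they also get absolute continuity with respect to integral-geometric measure, which we do not discuss. For first-order operators, and so for currents, their assumption is equivalent to admissibility; see also \cite{AR}. Other dimension estimates were obtained by Fourier-analytic methods in \cite{AW,Stolyarov}.

For higher-order operators the two assumptions are far apart. A scalar polynomial of odd degree has a nonzero root in every $2$-plane, so the projection argument only gives $\ell=1$. As pointed out in \cite{ADHR}, the operator $\partial_1^3+\partial_2^3+\partial_3^3$ in $\R^3$ has $\ell^*=2$. For a generic scalar third-order operator in $\R^n$, a dimension count gives $\ell^*\ge n-\sqrt{6n}$.

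\subsection{Outline of the argument}
We attach four numbers to each ball. The numbers $\alpha$ and $\beta$ measure how far $\nu$ is from a flat measure and from lying in an $\ell$-plane. The number $\gamma$ measures how far it is from being invariant along an $\ell$-plane, and $\Delta$ how far it is from solving $P(\partial)\nu=0$ for a fixed admissible $P$. We compare sums of their squares over locations and scales.
\begin{enumerate}
\item For every measure, $\alpha$ is controlled by $\beta$ and $\gamma$.
\item For every measure, both $\beta$ and the growth of the density are controlled by $\gamma$.
\item Admissibility implies that $\gamma$ is controlled by an \emph{arbitrarily small} multiple of $\alpha$ and a large multiple of $\Delta$.
\item The sum for $\Delta$ is bounded by a martingale square function of the coefficients $p_\ba$.
\end{enumerate}
The small constant in (3) allows us to absorb $\alpha$. The density is then finite and the $\beta$ numbers are square summable, so a theorem of Azzam and Tolsa gives rectifiability.

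\subsection{The role of the divergence-free tensor}
In general there is no $\ell$-plane on which the projected equation is elliptic. However, if $f$ solves a scalar equation with real symbol $S$, the tensor
\[
\mathrm{Re}\,(\nabla S)(D)f\otimes\overline{(\nabla S)(D)f},\qquad D:=-i\partial,
\]
is positive semidefinite and, at large scales, almost divergence-free. Both properties survive every orthogonal projection. As in \cite{DN}, we project to a space in which the object has full dimension. There, Serre's inequality \cite{Serre} takes the place of the $BV$ theory.

We sum these tensors over all equations of bounded order that $f$ approximately solves in a given cube. If the sum degenerates on a subspace $W$, the space of these equations is stable under differentiation of the symbol along $W$. When $\dim W>n-\ell$, admissibility then puts a nonzero constant among them.

\subsection{The nonconcentration theorem}
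The outcome of this argument is Theorem~\ref{thm:nc}. It concerns smooth functions and involves no positivity, so we prove it separately, in the appendix. Its dichotomy and its square-root scales are inspired by restriction theory \cite{BG}, and the use of derivatives of the symbol goes back to H\"ormander \cite{Hor}. We also borrow from \cite{Stolyarov} the idea of studying growth exponents of positive scalar solutions, from \cite{Tolsa} the $\alpha$ numbers, and from \cite{DS} the use of a Lipschitz stopping function.

\section{Preliminaries on flatness}

Fix $1\le\ell\le n$, $k\ge2$, and a nonempty compact set $\K$ of $\ell$-admissible polynomials of degree $k$. Until Section~\ref{sec:red}, $\nu$ is an arbitrary finite positive measure on $\R^n$. The constants in $C$ and $\lesssim$ depend only on $n,k,\K$, unless a subscript indicates otherwise. In particular this applies to dilation factors such as $CB$. Balls are open, $B_R:=B(0,R)$, and
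\[
\theta(x,r):=r^{-\ell}\nu(B(x,r)).
\]
The letter $q$ denotes a unit cube of the integer lattice, $x_q$ is its center, and $q^*:=5q$.

Subdividing into sets of diameter less than $r$, one sees that
\begin{equation}\label{eq:cover}
\int_{B(y,r)}\frac{d\nu(x)}{\nu(B(x,r))}\lesssim1 .
\end{equation}
In the same way, $\int_\Omega\theta(x,r)\,d\nu$ and $r^{-\ell}\sum\nu(CQ)^2$, where $Q$ runs over grid cubes of side comparable to $r$ that meet $\Omega$, bound each other once $\Omega$ is enlarged by $O(r)$. We use this without comment.

\subsection{Four coefficients}
We write $L$ for an affine $\ell$-plane and $\pi$ for a linear one. We identify $\pi$ with its orthogonal projection and set $\nabla_\pi:=\pi\nabla$. For a distribution $T$ and a ball $B$ of radius $r$, let
\[
\|T\|_{B,j}:=\sup\{|\langle T,\varphi\rangle|:\varphi\in C_c^\infty(B),\ r^i|\nabla^i\varphi|\le1\text{ for }0\le i\le j\}.
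\]
Put $J:=n+k+3$ and $\|\cdot\|_B:=\|\cdot\|_{B,J}$, and define
\begin{gather*}
\beta_L(B)^2:=\nu(B)\int_B\frac{\dist(x,L)^2}{r^2}\,d\nu,\qquad \gamma_\pi(B):=\|r\nabla_\pi\nu\|_{B,J+2},\\
\beta(B):=\min_L\beta_L(B),\qquad \gamma(B):=\min_\pi\gamma_\pi(B),\\
\alpha(B):=\min_{c\ge0,\,L}\big(\|\nu-c\Hs^\ell\res L\|_B+\beta_L(B)\big),\qquad
\Delta(B):=\min_{P\in\K}\|r^kP(\partial)\nu\|_B .
\end{gather*}
If $\pi$ is parallel to an optimal plane for $\alpha(B)$, then $\gamma_\pi(B)\lesssim\alpha(B)$. Each $F\in\{\alpha,\beta,\gamma,\Delta\}$ satisfies $F(B)\lesssim\nu(B)$. It is also almost monotone: if $B\subset B'$ and the ratio of the radii is at most $t$, then $F(B)\le C_tF(B')$. We write $F(y,r):=F(B(y,r))$ and
\[
[F]_r(\Omega):=r^{-n-\ell}\int_\Omega F(y,r)^2\,dy .
\]
By almost monotonicity, $r^{-\ell}\sum_iF(B_i)^2\lesssim[F]_{2r}(\bigcup_iB_i)$ for boundedly overlapping balls of radius $r$.

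\begin{lemma}[Tilt]\label{lem:tilt}
Let $B$ have radius $r$, let $L$ be parallel to $\pi$, and let $H:=r^{-1}\int_{2B}\dist(x,L)\,d\nu$. Then, for every $\pi'$,
\[
\nu(B)|\pi-\pi'|\lesssim\gamma_{\pi'}(2B)+H,\qquad \gamma_\pi(B)\lesssim\gamma(2B)+H .
\]
Moreover $H\lesssim\beta_L(2B)$.
\end{lemma}

\begin{proof}
Let $r=1$. If $L$ misses $3B$, then $\nu(B)\le H$. Otherwise let $z(x)$ be the normal component of $x$ relative to $L$, and let $\chi\in C_c^\infty(2B)$ be a cutoff equal to $1$ on $B$. For a unit vector $w\in\pi'$,
\[
\pi^\perp w\int\chi\,d\nu=\int\partial_w(\chi z)\,d\nu-\int z\,\partial_w\chi\,d\nu .
\]
This gives the first inequality. The second follows from $\gamma_\pi(B)\le\gamma_{\pi'}(B)+C\nu(B)|\pi-\pi'|$, and the last from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}[Control of $\alpha$]\label{lem:alpha}
For all $y$ and $r$,
\[
\alpha(y,r)\lesssim\beta(y,Cr)+\sum_{j\ge0}2^{-j(J-1)}(2^{-j}r)^{-n}\int_{B(y,Cr)}\gamma(y',C2^{-j}r)\,dy' .
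\]
\end{lemma}

\begin{proof}
Let $r=1$ and $B=B(y,1)$. Let $L$, parallel to $\pi$, be optimal for $\beta(CB)$, with $C$ large. If $L$ misses $2B$, take $c=0$. Otherwise use coordinates $(u,z)$ in which $L=\{z=0\}$. Fix nonnegative bump functions $\chi(z)$ and $\varphi_0(u)$, supported in $\{|z|<1\}$ and $L\cap3B$, with $\chi(0)=1$ and $\int\varphi_0=1$. Put $c:=\int\varphi_0\chi\,d\nu$.

A test function for $\|\cdot\|_B$ satisfies $\varphi(u,z)=\varphi(u,0)\chi(z)+O(|z|)$. Also $\varphi(\cdot,0)-(\int_L\varphi)\varphi_0=\dv\psi$, where $\psi$ has bounded support and $\|\psi\|_{C^J}\lesssim1$. Therefore
\[
|\langle\nu-c\Hs^\ell\res L,\varphi\rangle|\lesssim\beta(CB)+|\langle\nabla_\pi\nu,\chi\psi\rangle| .
\]
Using a mollifier with $J$ vanishing moments and partitions of unity, write $\chi\psi=\sum_{j\ge0}\sum_{B'}\psi_{B'}$. Here $B'$ runs over boundedly overlapping balls of radius $2^{-j}$, $\psi_{B'}\in C_c^\infty(B')$, and $|\nabla^i\psi_{B'}|\lesssim2^{-j(J-i)}$ for $i\le J+2$. By Lemma~\ref{lem:tilt},
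\[
|\langle\nabla_\pi\nu,\psi_{B'}\rangle|\lesssim2^{-j(J-1)}\Big(\gamma(2B')+2^j\int_{2B'}\dist(x,L)\,d\nu\Big).
\]
Sum over $B'$ and $j$.
\end{proof}

\subsection{The pointwise excess}
For $x\in\supp\nu$, let $X(x,r)$ be the smaller of $1$ and
\[
\min_{c\ge0,\ L\ni x}\left(\frac{\|\nu-c\Hs^\ell\res L\|^2_{B(x,4r)}}{\nu(B(x,r))^2}+\frac1{\nu(B(x,r))}\int_{B(x,4r)}\frac{\dist(\cdot,L)^2}{r^2}\,d\nu\right).
\]
We abbreviate $\theta(x,r)X(x,r)$ to $\theta X(x,r)$.

\begin{lemma}[Excess]\label{lem:excess}
\begin{enumerate}[{\rm (a)}]
\item $\int_{B_R}\theta X(x,r)\,d\nu\lesssim[\alpha]_{8r}(B_{R+r})$.
\item For every $\eps>0$ there is $\eps_0>0$ such that $X(x,r)\le\eps_0$ implies $|\theta(x,t)/\theta(x,r)-1|\le\eps$ for $r/16\le t\le2r$. In that case the optimal $c$ is comparable to $\theta(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=1$. For (a), let $B=B(y,1)$ and let $(c,L)$ be optimal for $\alpha:=\alpha(6B)$. For $x\in B$ put $d:=\dist(x,L)$. We claim that
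\[
\theta X(x,1)\lesssim\frac{\alpha^2}{\theta(x,1)}+\nu(6B)d^2+\int_{6B}\dist(\cdot,L)^2\,d\nu .
\]
This is clear if $d\ge1/4$ or $\alpha\ge\theta(x,1)$. Otherwise $c\lesssim\theta(x,1)$, and translating $L$ so that it contains $x$ changes the flat measure by $O(cd)$ in norm. The claim follows. By \eqref{eq:cover} we get $\int_B\theta X\,d\nu\lesssim\alpha^2$, and we integrate in $y$.

For (b), normalize $\theta(x,1)=1$. If $X\to0$ along a sequence, then $c$ stays bounded, and a subsequence of the positive measures converges weakly* in $B(x,4)$ to a flat measure through $x$.
\end{proof}

\subsection{Nonconcentration}
For a smooth vector-valued function $f$, let
\[
e_f(\Omega):=\int_\Omega\sum_{|\ba|\le k}|\partial^\ba f|^2 .
\]

\begin{theorem}[Nonconcentration]\label{thm:nc}
For every $\eta\in(0,1)$ there are $I\in\mathbb N$ and $c>0$ with the following property. Let $R$ be the $2^I$-th power of a positive integer, and let $\rho_i:=R^{2^{-i}}$ for $0\le i\le I$. Given $f$, let $\mathcal C_j$ be the family of unit cubes $q$ that meet $B_R$ and satisfy
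\[
e_f(q^*)>\rho^{\eta-j}e_f(B(x_q,n\rho))\qquad\text{for all }\rho\in\{\rho_0,\dots,\rho_I\}.
\]
Then, for every $P\in\K$,
\[
\sum_{q\in\mathcal C_\ell}\int_{q^*}|f|^2+\sum_{q\in\mathcal C_{\ell+1}}\min_\pi\int_{q^*}|\nabla_\pi f|^2
\lesssim_\eta R^{-c}e_f(B_{3nR})+R^4\int_{B_{3nR}}|P(\partial)f|^2 .
\]
\end{theorem}

Note that every $\rho_i$ is at least a fixed power of $R$, and that consecutive allowed values of $R$ have bounded ratio.

\section{Invariance along planes}

In this section we prove step (3) of the outline. We first bound the growth of the energy $\int\theta\,d\nu$. We then treat separately the points at which $\nu$ is far from invariant and those at which it is almost flat.

\subsection{Growth of the energy}

\begin{proposition}[Subpolynomial growth]\label{prop:growth}
For every $\eps\in(0,1)$ and every ball $B$ of radius $R\ge1$,
\[
\int_B\theta(x,1)\,d\nu\le C_\eps R^{\eps-\ell}\nu(2B)^2+C_{\eps,R}\,\Delta(2B)^2 .
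\]
\end{proposition}

\begin{proof}
Let $B=B_R$ and $\mathcal E(r,t):=\int_{B_t}\theta(x,r)\,d\nu$. Let $v$ be a mollification of $\nu$ at scale $1$. Since $\nu\ge0$, we have $\nu(q)^2\lesssim\int_{q^*}v^2$ and $e_v(q)\lesssim\nu(3q)^2$.

Apply Theorem~\ref{thm:nc} to $v$, with $\eta=\eps/4$, on boundedly overlapping balls of a large radius $R_0$. This bounds the sum of $\nu(q)^2$ over $\mathcal C_\ell$. Every other cube satisfies $\nu(q)^2\lesssim\rho^{\eta-\ell}e_v(B(x_q,n\rho))$ for some $\rho=\rho_i$. The sum of $\nu(q)^2$ over such cubes within a grid cube $Q$ of side $\rho$ is therefore at most a constant times
\[
\nu(Q)\big(\rho^{\eta-\ell}e_v(CQ)\big)^{1/2}\le\rho^{-\eta}e_v(CQ)+\rho^{2\eta-\ell}\nu(Q)^2 .
\]
After summing and rescaling, we obtain for some $c'=c'(\eps)>0$
\begin{equation}\label{eq:onestep}
\mathcal E(r,t)\le C_\eps R_0^{-c'}\mathcal E(r,t')+C_\eps\sum_i\rho_i^{\eps/2}\mathcal E(\rho_ir,t')+C_{\eps,R_0,R}\,\Delta(2B)^2,
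\end{equation}
whenever $r\ge1$ and $t':=t+C_1R_0r\le2R$. Here $C_1\ge1$ is a fixed constant.

Let $A$ be the supremum of $(r/R)^\eps(2-t/R)^\ell\mathcal E(r,t)$ over $r\ge1$ and $R\le t\le2R-r$. It is finite. If $2R-t\le2C_1R_0r$, the trivial bound $\mathcal E(r,t)\le r^{-\ell}\nu(2B)^2$ shows that the expression is at most $C_{R_0}R^{-\ell}\nu(2B)^2$. Otherwise $2R-t'\ge(2R-t)/2\ge R_0r$, and by \eqref{eq:onestep} it is at most
\[
2^\ell C_\eps\Big(R_0^{-c'}+\sum_i\rho_i^{-\eps/2}\Big)A+C_{\eps,R_0,R}\,\Delta(2B)^2 .
\]
Choose $R_0=R_0(\eps)$ so that the coefficient of $A$ is at most $1/2$. Absorb this term, and take $(r,t)=(1,R)$.
\end{proof}

We denote the total flatness of $B_R$, down to the unit scale, by
\[
\mathsf A(R):=\sum_{1\le2^\tau\le R}[\alpha]_{2^\tau}(B_R).
\]

\begin{lemma}[A single plane]\label{lem:plane}
For $\eps>0$ and $R\ge1$ there is a plane $\pi$ such that
\[
\sum_{q\cap B_R\ne\emptyset}\gamma_\pi(B(x_q,n+1))^2\le C_\eps R^\eps\mathsf A(CR)+C_{\eps,R}\,\Delta(B_{CR})^2 .
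\]
\end{lemma}

\begin{proof}
Take a lattice cube $Q_0$ that contains all these cubes and whose side is a power of two comparable to $R$. Subdivide it dyadically down to side $1$. Put $B'_q:=B(x_q,n+1)$. To a cube $Q$ of side $2^\tau$ assign a concentric ball $B_Q$ of radius $C2^\tau$, so large that Proposition~\ref{prop:growth} gives
\begin{equation}\label{eq:cube}
\sum_{q\subset Q}\nu(B'_q)^2\le C_\eps2^{\tau(\eps/2-\ell)}\nu(B_Q)^2+C_{\eps,R}\,\Delta(B_{CR})^2 .
\end{equation}
Let $\pi_Q$ be the direction of an optimal plane for $\alpha(2B_Q)$, and let $\pi:=\pi_{Q_0}$. If $\widehat Q$ is the parent of $Q$, Lemma~\ref{lem:tilt} gives $\nu(B_Q)|\pi_Q-\pi_{\widehat Q}|\lesssim\alpha(2B_{\widehat Q})$. Moreover
\[
\gamma_\pi(B'_q)^2\lesssim\alpha(2B_q)^2+\log(2R)\,\nu(B'_q)^2\sum_{q\subset Q\subsetneq Q_0}|\pi_Q-\pi_{\widehat Q}|^2 .
\]
Sum over $q$, exchange the two sums, and use \eqref{eq:cube}.
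\end{proof}

\subsection{Points far from invariance}
For $h\in(0,1)$ let
\[
F_h:=\{x\in\supp\nu:\ \gamma(x,1)>h\,\nu(B(x,2))\}.
\]
Let $v$ be the mollification of $\nu$ at a scale $\sigma\le1$. Then
\[
\gamma_\pi(B(x,1))\lesssim\|\nabla_\pi v\|_{L^2(B(x,1))}+\sigma\nu(B(x,2)).
\]
Fix $\sigma=\sigma(h)$ so small that the last term can be absorbed on $F_h$. Using \eqref{eq:cover}, we get for every $q$
\begin{equation}\label{eq:far}
\int_{F_h\cap q}\theta(x,2)\,d\nu\lesssim\sup_{F_h\cap q}\theta(\cdot,2)^2\lesssim_h\min_\pi\int_{q^*}|\nabla_\pi v|^2 .
\end{equation}
In the next two lemmas it suffices to consider radii allowed in Theorem~\ref{thm:nc}.

\begin{lemma}[Power gain]\label{lem:gain}
There is $c_1\in(0,1)$, independent of $h$, such that for every ball $B$ of radius $R\ge1$
\[
\int_{F_h\cap B}\theta(x,2)\,d\nu\le C_hR^{-c_1-\ell}\nu(CB)^2+C_{h,R}\,\Delta(CB)^2 .
\]
\end{lemma}

\begin{proof}
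Apply Theorem~\ref{thm:nc} to $v$ with $\eta=1/4$, and write $\Delta:=\Delta(CB)$. By \eqref{eq:far} and Proposition~\ref{prop:growth}, the cubes in $\mathcal C_{\ell+1}$ contribute at most $C_hR^{-c/2-\ell}\nu(CB)^2+C_{h,R}\Delta^2$. If $x\in F_h\cap B$ lies in another cube $q$, the same two results give, for some $\rho=\rho_i$,
\[
\theta(x,2)^2\lesssim_h\rho^{-3/4-\ell}e_v(B(x_q,n\rho))\lesssim_h\rho^{-1/2}\theta(x,C\rho)^2+C_{h,R}\Delta^2 .
\]
By \eqref{eq:cover}, the points at which the second term dominates contribute at most $C_{h,R}\Delta^2$. The others contribute at most $C_h\sum_i\rho_i^{-1/4}\int_B\theta(x,C\rho_i)\,d\nu$. We conclude by the rescaled Proposition~\ref{prop:growth}, with $\eps=2^{-I}/8$.
\end{proof}

This bound does not improve when $\nu$ is almost flat on most of $B$. A second application of Theorem~\ref{thm:nc}, now to a tangential derivative, replaces the mass by the flatness.

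\begin{lemma}[Linear bound]\label{lem:linear}
There is $c_2>0$, independent of $h$, such that for $R\ge1$
\[
\int_{F_h\cap B_R}\theta(x,2)\,d\nu\le C_hR^{-c_2}\mathsf A(CR)+C_{h,R}\,\Delta(B_{CR})^2 .
\]
\end{lemma}

\begin{proof}
Let $\eta:=c_1/4$, and let $I,c$ be given by Theorem~\ref{thm:nc}. Fix $\eps:=\frac12\min(c,2^{-I}c_1/8)$. We omit terms of the form $C_{h,R}\Delta(B_{CR})^2$. Let $\pi$ be given by Lemma~\ref{lem:plane} for the radius $C'R$, with $C'$ a large fixed constant, and put $f:=\nabla_\pi v$. Then
\[
e_f(B_{C'R})\lesssim_hR^\eps\mathsf A(CR).
\]
By \eqref{eq:far} and Theorem~\ref{thm:nc} applied to $f$, the cubes in $\mathcal C_\ell$ contribute at most $C_hR^{\eps-c}\mathsf A(CR)$.

Every remaining point $x\in F_h\cap B_R$ satisfies, for some $\rho=\rho_i$,
\begin{equation}\label{eq:spread}
\theta(x,2)^2\lesssim_h\rho^{\eta-\ell}e_f(B(x,2n\rho)).
\end{equation}
Fix $\rho$, and cover $B_R$ by boundedly overlapping balls $U$ of radius $\rho$. Let $U'\supset4nU$ be a fixed dilate of $U$, large enough for Lemma~\ref{lem:gain}. There are two cases.

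Suppose that $e_f(U')\ge\rho^{-c_1/2-\ell}\nu(U')^2$. By Lemma~\ref{lem:gain}, $U$ contributes at most $C_h\rho^{-c_1/2}e_f(U')$. The total over such balls is at most $C_h\rho^{-c_1/2}R^\eps\mathsf A(CR)$.

In the opposite case, \eqref{eq:spread} gives $\theta(x,2)\lesssim_h\rho^{-c_1/8}\theta(x,2^\tau)$ for the points $x\in U$ under consideration, where $\tau\ge1$ and $2^\tau$ is comparable to $\rho$. Since $x\in F_h$, we have $X(x,2)\gtrsim h^2$. Hence, for $\eps_0=\eps_0(h)$ small, there is a largest $\tau'\in[1,\tau]$ with $X(x,2^{\tau'})>\eps_0$. Lemma~\ref{lem:excess}(b), applied at the scales above $2^{\tau'}$, yields
\[
\theta(x,2^\tau)\le2^{\eps(\tau-\tau')}\theta(x,2^{\tau'})\lesssim_hR^\eps\sum_{j=1}^\tau\theta X(x,2^j).
\]
By Lemma~\ref{lem:excess}(a), these points contribute at most $C_h\rho^{-c_1/8}R^\eps\mathsf A(CR)$. The lemma follows with $c_2=\eps$.
\end{proof}

\subsection{Almost flat points}

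\begin{lemma}[Linearization]\label{lem:flat}
For every $\eps>0$ there are $T\in\mathbb N$ and $\eps_1>0$ such that, if $X(x,2^\tau)\le\eps_1$ for $1\le\tau\le T$, then
\[
\gamma(x,1)^2\le\eps\,\nu(B(x,2))^2\max_{1\le\tau\le T}2^{-\tau}X(x,2^\tau)+\eps_1^{-1}\Delta(x,2^T)^2,
\]
and $\theta(x,2^\tau)/\theta(x,2)\in[\frac12,2]$ for $1\le\tau\le T$.
\end{lemma}

\begin{proof}
The last assertion follows from Lemma~\ref{lem:excess}(b) when $\eps_1$ is small in terms of $T$. Suppose that the first one fails for measures $\nu_i$, with $T=i$ and with $\eps_1$ tending to zero as fast as we please. Normalize so that $x=0$ and $\nu_i(B_2)=1$, and let $\gamma_i>0$ be the value of $\gamma(0,1)$. Then $\gamma_i\to0$ and $X(0,2^\tau)\le\eps^{-1}2^\tau\gamma_i^2$ for $\tau\le i$. Also $\gamma_i^{-1}P_i(\partial)\nu_i\to0$ in distributions, for some $P_i\in\K$.

Let $\omega_{i,\tau}$ be the optimal flat measure for $X(0,2^\tau)$. Comparing consecutive scales and using homogeneity, we get $\|\omega_{i,\tau}-\omega_{i,\tau+1}\|_{B_R}\lesssim_\eps\gamma_i2^{\tau/2}R^\ell$ for $\tau<i$ and all $R$. Hence $\sigma_i:=(\nu_i-\omega_{i,1})/\gamma_i$ satisfies
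\begin{equation}\label{eq:sigma}
\|\sigma_i\|_{B_R}\lesssim_\eps R^{\ell+1/2},\qquad 1\le R\le2^i .
\end{equation}
Rotate so that $\omega_{i,1}$ is carried by $L=\{z=0\}$, in coordinates $(u,z)\in\R^\ell\times\R^{n-\ell}$. Along a subsequence, $\sigma_i$ converges to a tempered distribution $\sigma$, $\nu_i\to c\Hs^\ell\res L$ with $c>0$, and the rotated $P_i$ converge to an admissible $P$.

By Lemma~\ref{lem:tilt}, the plane of $\omega_{i,\tau}$ makes an angle $O_{\eps,\tau}(\gamma_i)$ with $L$. Thus $\int_{B_R}|z|^2\,d\nu_i=O_{\eps,R}(\gamma_i^2)$, and $\sigma$ is annihilated by all quadratic monomials in $z$. It follows that
\[
\sigma=a(u)\,\delta_0(z)+b(u)\cdot\nabla\delta_0(z)
\]
for some tempered distributions $a,b$. Since $\nabla_u\omega_{i,1}=0$, we have $P(\partial)\nabla_u\sigma=0$. So $\hat a(\xi')+i\hat b(\xi')\cdot\xi''$ vanishes on the open set $\{\xi'\ne0,\ P(\xi',\xi'')\ne0\}$. By admissibility and homogeneity, $P(\xi',\cdot)\not\equiv0$ for every $\xi'\ne0$. Therefore $\hat a$ and $\hat b$ are supported at the origin, and $a,b$ are polynomials. By \eqref{eq:sigma}, $a$ is constant and $b$ is affine.

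Let $A:=-c^{-1}\nabla b$, and let $\pi_i$ be the graph of $\gamma_iA$. For $w\in\R^\ell$,
\[
\gamma_i^{-1}\partial_{(w,\gamma_iAw)}\nu_i=\partial_{(w,0)}\sigma_i+\partial_{(0,Aw)}\nu_i\longrightarrow0
\]
in distributions. These distributions are bounded in $\|\cdot\|_{B_2,J+1}$, so by Arzel\`a--Ascoli they tend to zero in $\|\cdot\|_{B_1,J+2}$. Thus $\gamma_i\le\gamma_{\pi_i}(B_1)=o(\gamma_i)$, a contradiction.
\end{proof}

\subsection{The invariance estimate}

\begin{proposition}[Invariance]\label{prop:invariance}
For every $\eps>0$ there are $R\ge1$ and $a_\tau\ge0$, independent of $\nu$, such that $\sum_\tau a_\tau\le\eps$ and
\[
[\gamma]_{1/4}(B_R)\le\sum_{1\le2^\tau\le CR}a_\tau[\alpha]_{2^\tau}(B_{CR})+C_\eps\Delta(B_{CR})^2 .
\]
\end{proposition}

\begin{proof}
Put $g(x):=\gamma(x,1)^2/\nu(B(x,2))$. Let $t>0$ be small, and let $B=B(y,1/4)$. If $\nu(2B)\ge t\nu(10B)$, we average $\gamma(B)^2\lesssim\gamma(x,1)^2$ over $x\in2B$ and get $\gamma(B)^2\lesssim t^{-1}\int_{2B}g\,d\nu$. Otherwise $X(x,4)\gtrsim1$ on $B\cap\supp\nu$ by Lemma~\ref{lem:excess}(b), and so $\gamma(B)^2\lesssim\nu(B)^2\lesssim t\int_B\theta X(x,4)\,d\nu$. Consequently
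\[
[\gamma]_{1/4}(B_R)\lesssim t^{-1}\int_{B_{2R}}g\,d\nu+t\int_{B_{2R}}\theta X(x,4)\,d\nu .
\]
Let $T,\eps_1$ be given by Lemma~\ref{lem:flat} for a parameter $\eps'$. Where the hypothesis of that lemma holds,
\[
g(x)\lesssim\eps'\sum_{\tau=1}^T2^{-\tau}\theta X(x,2^\tau)+\frac{\Delta(x,2^T)^2}{\eps_1\,\nu(B(x,2))}.
\]
Where it fails and $x\notin F_h$,
\[
g(x)\lesssim h^2\theta(x,2)\le h^22^{T\ell}\eps_1^{-1}\sum_{\tau=1}^T\theta X(x,2^\tau).
\]
On $F_h$ we use $g\lesssim\theta(\cdot,2)$ and Lemma~\ref{lem:linear}. By Lemma~\ref{lem:excess}(a) and \eqref{eq:cover}, the desired inequality holds for $R\ge2^T$, with
\[
\sum_\tau a_\tau\lesssim t+t^{-1}\big(\eps'+h^2T2^{T\ell}\eps_1^{-1}+C_hR^{-c_2}\log R\big).
\]
Choose $t$, $\eps'$, $h$ and $R$, in this order.
\end{proof}

\section{Rectifiability}

\subsection{Almost monotonicity of the density}
Let $\delta:\R^n\to(0,\infty)$ be $\kappa$-Lipschitz, with $\kappa\le1/8$ and $\inf\delta>0$. We suppress the scales below $\delta$ with the weight
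\[
m(x,r):=\Big(\frac r{\max(r,\delta(x))}\Big)^{n+1}.
\]
For $t\ge1$ it satisfies
\begin{equation}\label{eq:weight}
m(x,r)\le m(x,tr)\le t^{n+1}m(x,r),\qquad m(x,r)\le\Big(1+\kappa\frac{|x-y|}r\Big)^{n+1}m(y,r).
\end{equation}
Fix $r_1>0$ and put
\[
[F]^m_r:=r^{-n-\ell}\int m(y,r)F(y,r)^2\,dy,\qquad\tot F:=\int_0^{r_1}[F]^m_r\,\frac{dr}r,\qquad\mathsf E:=r_1^{-\ell}\nu(\R^n)^2 .
\]
For our four coefficients $\tot F$ is finite, because $\inf\delta>0$. Replacing $r_1$ by a multiple of it changes $\tot F$ by at most a multiple of $\mathsf E$, uniformly for multiples larger than $1$.

Let $\phi$ be smooth, with $\phi=0$ on $[1,\infty)$ and $\phi''>0$ on $[0,1)$. Put $\Gamma(w):=\phi(|w|^2)$, $\Phi(w):=-2\phi'(|w|^2)$ and $\Psi(w):=4\phi''(|w|^2)$. These functions are positive on $B_1$, and $\nabla\Gamma=-w\Phi$, $\nabla\Phi=-w\Psi$. Define a smoothed density and its total at the stopping scales by
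\[
\tilde\theta(x,r):=r^{-\ell}\int\Phi\Big(\frac{x-y}r\Big)\,d\nu(y),\qquad
\mathsf T:=\int_0^{r_1}\int_{\{\delta>r\}}m\,\tilde\theta\,d\nu\,\frac{dr}r .
\]

\begin{proposition}[Almost monotonicity]\label{prop:mono}
If $\kappa$ is smaller than a fixed constant, then $\mathsf T+\tot\beta\lesssim\tot\gamma+\mathsf E$.
\end{proposition}

\begin{proof}
We have $r\partial_rm=(n+1)m1_{\{\delta>r\}}$, and $m\tilde\theta\to0$ uniformly as $r\to0$. Hence
\begin{equation}\label{eq:telescope}
(n+1)\mathsf T\le C\mathsf E+\int_0^{r_1}\mathsf I(r)\,\frac{dr}r,\qquad\mathsf I(r):=-\int m\,r\partial_r\tilde\theta\,d\nu .
\end{equation}
We estimate $\mathsf I$ at the scale $r=1$. Let $Y:=(w\Phi)*\nu=-\nabla\Gamma*\nu$. For every $\pi$,
\begin{equation}\label{eq:identity}
-\partial_r\tilde\theta=(\ell\Phi-|w|^2\Psi)*\nu=\dv(\pi Y)-(|\pi^\perp w|^2\Psi)*\nu .
\end{equation}

Let $\Lambda$ be large and $\kappa\Lambda$ small. Take a smooth partition of unity $\chi_i$ at scale $\Lambda$, subordinate to boundedly overlapping balls $B(x_i,\Lambda)$. Let $\pi_i$ be optimal for $\gamma_i:=\gamma(x_i,2\Lambda)$, and put $m_i:=m(x_i,1)$ and $\tilde m:=\sum m_i\chi_i$. By \eqref{eq:weight}, and since $m=1$ on $\{\delta\le1\}$,
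\[
|\tilde m-m|+|\nabla\tilde m|\lesssim\kappa\Lambda\,m1_{\{\delta>1/2\}} .
\]
Also $|Y|+|\partial_r\tilde\theta|\lesssim\theta(\cdot,1)$. So the error made by replacing $m$ with $\tilde m$ in $\mathsf I(1)$, and the integral $\int|\nabla\tilde m||Y|\,d\nu$, are both at most a constant times
\[
\mathsf R:=\kappa\Lambda\int_{\{\delta>1/4\}}m(x,\tfrac14)\,\tilde\theta(x,\tfrac14)\,d\nu .
\]
We now use \eqref{eq:identity} with $\pi=\pi_i$ on the support of $\chi_i$.

Every ball $B$ of radius $1/4$ has an index $i$ with $\chi_i\gtrsim1$ on $B$, and $\iint_{B\times B}|\pi_i^\perp(x-y)|^2\,d\nu\,d\nu\gtrsim\beta(B)^2$. Thus the last term of \eqref{eq:identity} contributes at most $-c[\beta]^m_{1/4}$, with $c>0$ independent of $\Lambda$.

For the other term we write
\[
\int\chi_i\dv(\pi_iY)\,d\nu=\int\dv(\chi_i\pi_iY)\,d\nu-\int\nabla\chi_i\cdot\pi_iY\,d\nu .
\]
Since $\pi_iY=-\Gamma*\nabla_{\pi_i}\nu$, we have $\|\chi_i\pi_iY\|_{C^{J+2}}\le C_\Lambda\gamma_i$. The first integral on the right is therefore at most $C_\Lambda\gamma_i^2$.

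To estimate the second, fix a unit ball $B$, and let $\pi$ be the direction of an optimal plane for $\beta(4B)$. Then
\[
\sum_im_i\nabla\chi_i\cdot\pi_iY=\nabla\tilde m\cdot\pi Y+\sum_im_i\nabla\chi_i\cdot(\pi_i-\pi)Y .
\]
The first term is covered by $\mathsf R$. If $B$ meets $\supp\chi_i$, Lemma~\ref{lem:tilt} shows that $\nu(2B)|\pi_i-\pi|$ and $\sup_B|\pi Y|\lesssim\gamma_\pi(2B)$ are at most $C\beta(4B)+C_\Lambda\gamma_i$. From the definition of $Y$ we also get $\int_B|\pi^\perp Y|\,d\nu\lesssim\nu(2B)\beta(4B)$. Hence
\[
\int_B|\nabla\chi_i||\pi_i-\pi||Y|\,d\nu\le C\Lambda^{-1}\beta(4B)^2+C_\Lambda\gamma_i^2 .
\]
Summing over a boundedly overlapping cover by unit balls, we conclude that
\[
\mathsf I(1)\le-c[\beta]^m_{1/4}+C\Lambda^{-1}[\beta]^m_8+C_\Lambda[\gamma]^m_{4\Lambda}+C\mathsf R .
\]
Rescale and insert this in \eqref{eq:telescope}. The terms $\mathsf R$ integrate to at most $\kappa\Lambda\mathsf T$. It remains to choose $\Lambda$ large and then $\kappa$ small.
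\end{proof}

\begin{proposition}[Main inequality]\label{prop:main}
There is $\kappa>0$, depending only on $n,k,\K$, such that
\[
\mathsf T+\tot\beta\lesssim\mathsf E+\tot\Delta .
\]
\end{proposition}

\begin{proof}
Square Lemma~\ref{lem:alpha} and integrate. The Cauchy--Schwarz inequality and \eqref{eq:weight} lose a factor $O(2^{j(2n+1)})$ on the square of the $j$-th term, and the factor $2^{-2j(J-1)}$ compensates for this. With Proposition~\ref{prop:mono} we get
\[
\tot\alpha\lesssim\tot\beta+\tot\gamma+\mathsf E\lesssim\tot\gamma+\mathsf E .
\]
Next, translate and rescale Proposition~\ref{prop:invariance} to the ball $B(y,Rr)$, and integrate against $m(y,r/4)\,dy$. If $\kappa R\le1$, this weight is comparable to a constant on $B(y,CRr)$, and we find
\[
[\gamma]^m_{r/4}\lesssim\sum_\tau a_\tau[\alpha]^m_{2^\tau r}+C_\eps[\Delta]^m_{CRr}.
\]
Thus $\tot\gamma\le C\eps\tot\alpha+C_\eps(\tot\Delta+\mathsf E)$. Choose $\eps$ small enough to absorb $\tot\alpha$, then choose $\kappa$, and apply Proposition~\ref{prop:mono} again.
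\end{proof}

\subsection{Some reductions}\label{sec:red}
Now let $\nu$ and $p=(p_\ba)$ be as in Theorem~\ref{thm:main}. Multiplying \eqref{eq:pde} by a cutoff produces only lower-order terms of the same form, so we may assume that $\nu$ is a finite measure on $\R^n$ and $p\in L^1(\nu)$. Replacing $\nu$ by $(1+|p|)\nu$, we may assume $|p|\le1$. This multiplies the upper density by a positive finite factor almost everywhere. Applying the Laplacian to \eqref{eq:pde}, we may assume $k\ge2$.

Fix finitely many dyadic lattices such that every ball is contained in a cube of comparable size from one of them. Let $P_Q$ be the $\nu$-average of $P_x$ over a cube $Q$. Admissibility is an open condition. By martingale convergence and Egorov's theorem, almost all of $G$ is thus covered by countably many compact sets $E$ with the following property: there is a compact set $\K$ of admissible polynomials that contains $P_Q$ for all sufficiently small cubes $Q$ meeting $E$. We fix such $E$ and $\K$, and take $\kappa$ from Proposition~\ref{prop:main}. We are free to replace $E$ by a compact subset.

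Given $M>0$ and $\delta_*>0$, define
\begin{gather*}
r_x:=\sup\{r:\theta(x,r)>M\}\qquad(x\in E,\ \sup\emptyset:=0),\\
\delta(y):=\max\Big\{\delta_*,\ \kappa\dist(y,E),\ \sup_{x\in E}\big(r_x-\kappa|x-y|\big)\Big\}.
\end{gather*}
Note that $r_x^\ell\le\nu(\R^n)/M$.

\begin{lemma}[Summability of the defect]\label{lem:defect}
For small $r_1$ we have $\tot\Delta\le M\omega(r_1)$, where $\omega(r_1)\to0$ as $r_1\to0$, and $\omega$ does not depend on $M$ or $\delta_*$.
\end{lemma}

\begin{proof}
If $t\ge\delta(y)$, there is $x\in E$ with $|x-y|\le t/\kappa$, and then $r_x\le2t$. Hence $\nu(B(y,t))\le\nu(B(x,3t/\kappa))\lesssim Mt^\ell$. It follows that, for all $y$ and $r$,
\begin{equation}\label{eq:mtheta}
m(y,r)\,r^{-\ell}\nu(B(y,Cr))\lesssim M\min(1,r/\delta(y)).
\end{equation}
On the region $\dist(y,E)>r/\kappa$ we use $\Delta(y,r)\lesssim\nu(B(y,r))$. By \eqref{eq:mtheta} and Fubini's theorem, this region contributes at most
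\[
CM\int_{\R^n\setminus E}\min\Big(1,\frac{r_1}{\dist(x,E)}\Big)\,d\nu(x).
\]
The integral tends to zero with $r_1$.

If $\dist(y,E)\le r/\kappa$, take a dyadic cube $Q\supset B(y,2r/\kappa)$ of side comparable to $r$. Then $P_Q\in\K$. Write $p-p_Q=\sum_{j\ge0}d_j$ on $Q$, where $p_Q$ is the average and $d_j$ is the martingale difference with mean zero on each descendant of $Q$ of generation $j$. If $r|\nabla\psi|\lesssim1$, then $|\int_Q\psi\,d_j\,d\nu|\lesssim2^{-j}\int_Q|d_j|\,d\nu$. By \eqref{eq:pde},
\[
P_Q(\partial)\nu=\sum_{|\ba|=k}\partial^\ba\big((p_Q-p)_\ba\nu\big)-\sum_{|\ba|<k}\partial^\ba(p_\ba\nu).
\]
Therefore
\[
\Delta(y,r)^2\lesssim\nu(Q)\Big(\sum_{j\ge0}2^{-j}\int_Q|d_j|^2\,d\nu+r^2\nu(Q)\Big).
\]
Each cube is used for a set of pairs $(y,r)$ of bounded $r^{-n-1}dy\,dr$ measure. By \eqref{eq:mtheta}, this region contributes at most $CM$ times the sum of $r_1^2\nu(\R^n)$ and the squared $L^2(\nu)$ norms of the martingale differences of $p$ at scales below $Cr_1$. By orthogonality, this sum tends to zero with $r_1$.
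\end{proof}

\subsection{Proof of the rectifiability theorem}
Proposition~\ref{prop:main} and Lemma~\ref{lem:defect} give
\begin{equation}\label{eq:final}
\mathsf T+\tot\beta\lesssim r_1^{-\ell}\nu(\R^n)^2+M\omega(r_1).
\end{equation}

\medskip
\noindent\emph{Finite density.} Suppose that $\Theta^{*,\ell}(\nu,\cdot)=\infty$ on $E$, so that $r_x>0$ on $E$. We must show that $\nu(E)=0$. Call $x\in E$ \emph{dominant} if $r_y-\kappa|x-y|\le2r_x$ for all $y\in E$. If $x$ is not dominant, there is $y\in E$ with $r_y>2r_x$ and $|x-y|<r_y/\kappa$. The radii are bounded, so iteration ends at a dominant point. Hence the balls $B(x,2r_x/\kappa)$ with $x$ dominant cover $E$.

By the $5r$-covering lemma and the definition of $r_x$, there are finitely many dominant points $x_i$, with disjoint balls $B_i:=B(x_i,r_{x_i})$, such that $\nu(E)\lesssim M\sum_ir_{x_i}^\ell$. Assume that $M$ is so large that all $r_x\le r_1$, and take $\delta_*\le\min_ir_{x_i}$. Then $r_{x_i}/2<\delta<3r_{x_i}$ on $B_i$, and $\nu(B_i)\ge Mr_{x_i}^\ell$. Keeping only the scales $r_{x_i}/4<r<r_{x_i}/2$ over $B_i$, we get
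\[
\mathsf T\gtrsim\sum_ir_{x_i}^{-\ell}\nu(B_i)^2\ge M^2\sum_ir_{x_i}^\ell\gtrsim M\nu(E).
\]
Divide \eqref{eq:final} by $M$, and let $M\to\infty$ and then $r_1\to0$. This gives $\nu(E)=0$ and proves (i).

\medskip
\noindent\emph{Rectifiability.} By (i) we may assume that $\theta(x,r)\le M$ for all $x\in E$ and $r>0$. We also assume that $\Theta^{*,\ell}(\nu,\cdot)>0$ on $E$. Let
\[
\beta_2(x,r)^2:=r^{-\ell-2}\inf_L\int_{B(x,r)}\dist(\cdot,L)^2\,d\nu .
\]
If $r\ge\delta_*$ and $B(y,r/2)$ meets $E$, then $m(y,r)=1$ and
\[
\int_{E\cap B(y,r/2)}\beta_2(x,r/2)^2\,d\nu\lesssim r^{-\ell}\beta(y,r)^2 .
\]
Integrate in $y$ and $r$, use \eqref{eq:final}, and let $\delta_*\to0$. We obtain $\int_0^1\beta_2(x,r)^2\frac{dr}r<\infty$ for $\nu$-a.e.\ $x\in E$.

Azzam and Tolsa \cite[Theorem~1.1]{AT} proved that a finite measure is $\ell$-rectifiable if, at almost every point, its upper $\ell$-density is positive and finite and this integral is finite. Their theorem applies to $\nu\res E$, which has smaller $\beta_2$ numbers than $\nu$ and the same upper density almost everywhere on $E$.

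Finally, at almost every $x\in E$ the blowups of $\nu$ converge to a positive multiple of $\Hs^\ell$ on the tangent plane, and $x$ is a Lebesgue point of $p$. Passing to the limit in \eqref{eq:pde}, we see that $P_x(\partial)$ annihilates this flat measure. So $P_x$ vanishes on the normal space, which proves (ii).\qed

\subsection{Proof of Theorem \ref{thm:Afree}}
Write $\mathcal A=\sum A_\ba\partial^\ba$ and $\mu=\lambda|\mu|$. Apply Theorem~\ref{thm:main} with $\nu=|\mu|$ and $p_\ba=A_\ba\lambda$. The polynomial $P_x=\mathbb A(\cdot)\lambda(x)$ is $\ell$-admissible exactly when $\lambda(x)\notin\mathcal N^{\ell-1}$. If $\ell^*\ge1$, this holds almost everywhere for $\ell=\ell^*$, which gives the first assertion. The case $\ell^*=0$ is trivial. On a set $E$ of $\sigma$-finite $\Hs^\ell$ measure, the upper $\ell$-density of $|\mu|$ is positive $|\mu|$-almost everywhere. Thus $|\mu|\res(E\cap G)$ is $\ell$-rectifiable, and it vanishes if $E$ is purely unrectifiable.\qed

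\appendix

\section{The nonconcentration theorem}

We prove Theorem~\ref{thm:nc}. Write $e:=e_f$. Let $\mathcal P$ be the space of real scalar polynomials of degree at most $k$, with a fixed Euclidean norm. To a subspace $\mathcal I\subset\mathcal P$ with orthonormal basis $(S)$ we associate the positive semidefinite matrix field
\[
\mathsf M_{ab}:=\sum_S\mathrm{Re}\,\Big((\partial_aS)(D)f\cdot\overline{(\partial_bS)(D)f}\Big).
\]
We write $\mathsf M(Q):=\int_Q\mathsf M$. We denote by $\lambda_j$ the $j$-th largest eigenvalue, with $\lambda_{n+1}:=0$.

\subsection{Projecting the tensor}
Serre's inequality \cite{Serre} states that a smooth, compactly supported field $\mathsf N$ of positive semidefinite symmetric $j\times j$ matrices on $\R^j$ satisfies
\begin{equation}\label{eq:serre}
\big\|(\det\mathsf N)^{1/j}\big\|_{L^{j/(j-1)}}\le C_j\|\dv\mathsf N\|_{L^1}.
\end{equation}
For $j=1$ this is the fundamental theorem of calculus.

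\begin{lemma}[One square-root step]\label{lem:step}
Let $Q$ be a cube of side $\rho^2$ with $e(Q)>0$, divided into cubes of side $\rho\in\mathbb N$. Let $1\le K\le\rho$, $1\le j\le n$ and $t>0$. Assume that
\[
\int_Q|S(D)f|^2\le K\rho^{-4}|S|^2e(Q)\qquad\text{for all }S\in\mathcal I .
\]
Let $\mathcal F$ be the family of the subcubes $Q'$ at distance at least $\rho^2/K$ from $\partial Q$ such that
\[
\lambda_j(\mathsf M(Q'))\ge t\,e(Q')\qquad\text{and}\qquad e(Q')\ge(K^2/t)^j\rho^{-j}e(Q).
\]
Then $\sum_{Q'\in\mathcal F}e(Q')\lesssim e(Q)/K$.
\end{lemma}

\begin{proof}
Taylor's formula gives the polynomial identity
\begin{multline*}
(\xi-\zeta)\cdot\nabla S(\xi)\,\partial_bS(\zeta)=S(\xi)\,\partial_bS(\zeta)-S(\zeta)\sum_\ba\frac{(\zeta-\xi)^\ba}{\ba!}\,\partial^\ba\partial_bS(\xi)\\
+\partial_bS(\zeta)\sum_{|\ba|\ge2}\frac{(\zeta-\xi)^\ba}{\ba!}\,\partial^\ba S(\xi).
\end{multline*}
Read it as an identity of sesquilinear differential operators applied to $(f,f)$. Here $\xi$ and $\zeta$ stand for $D$ acting on the first and on the conjugated factor, and $\xi-\zeta$ stands for $D$ acting on the product. We get $\dv\mathsf M=\sum_{|\ba|\le k}\partial^\ba E_\ba$, where each $E_\ba$ is quadratic in the derivatives of $f$ of order at most $k$. For $|\ba|\le1$, every term of $E_\ba$ has a factor $S(D)f$ or its conjugate. Thus $\|E_\ba\|_{L^1(Q)}\lesssim K\rho^{-2}e(Q)$ for $|\ba|\le1$, and $\|E_\ba\|_{L^1(Q)}\lesssim e(Q)$ in general.

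Take a cutoff $\chi\in C_c^\infty(Q)$ that equals $1$ on the cubes of $\mathcal F$ and satisfies $|\nabla^i\chi|\lesssim(K\rho^{-2})^i\le\rho^{-i}$. Take a nonnegative mollifier $\varphi_\rho$ at scale $\rho$, with $\varphi_\rho\gtrsim\rho^{-n}$ on $[-\rho,\rho]^n$. Then $\widetilde{\mathsf M}:=\varphi_\rho*(\chi\mathsf M)$ is positive semidefinite and
\[
\|\dv\widetilde{\mathsf M}\|_{L^1}\lesssim K\rho^{-2}e(Q).
\]

For each $Q'\in\mathcal F$, some principal $j\times j$ minor of $\mathsf M(Q')$ is $\gtrsim(t\,e(Q'))^j$. Splitting $\mathcal F$, we may assume that it is always the minor in the first $j$ coordinates. Let $\mathsf N$ be the corresponding block of $\widetilde{\mathsf M}$, integrated in the other $n-j$ variables. Then $\|\dv\mathsf N\|_{L^1(\R^j)}\lesssim K\rho^{-2}e(Q)$.

Let $\Omega\subset\R^j$ be the projection of the union of the cubes in $\mathcal F$. There are at most $(t\rho/K^2)^j$ such cubes, so $|\Omega|^{1/j}\le t\rho^2/K^2$. At a point of $\Omega$, the matrix $\mathsf N$ dominates a constant times $\rho^{-j}$ times the sum of the blocks of $\mathsf M(Q')$ over the cubes above that point. The function $\det^{1/j}$ is superadditive on positive semidefinite matrices. By H\"older's inequality and \eqref{eq:serre}, therefore,
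\[
t\sum_{Q'\in\mathcal F}e(Q')\lesssim\int_\Omega(\det\mathsf N)^{1/j}\lesssim|\Omega|^{1/j}K\rho^{-2}e(Q)\le\frac tK\,e(Q).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:nc}}
Choose an integer $d\ge2$ with $7nd\,2^{-d}\le\eta$. Set $I:=d(\dim\mathcal P+1)$ and $K:=\rho_I^{1/2}$. Constants may now depend on $\eta$, and we may assume that $R$ is large. Consider nested grids of sides $\rho_0,\dots,\rho_I$, shifted by a common integer vector. Each unit cube $q$ meeting $B_R$ has ancestors $Q_I\subset\dots\subset Q_0\subset B_{3nR}$. We ignore cubes with $e(Q)=0$. Define a quadratic form on $\mathcal P$ by
\[
\mathsf G_Q(S):=\frac1{e(Q)}\int_Q|S(D)f|^2\lesssim|S|^2 .
\]
For $Q$ of side $\rho$, let $\mathcal I(Q)$ be the span of the eigenvectors of $\mathsf G_Q$ with eigenvalue at most $\rho^{-2}$. A \emph{block} is a range of generations $i_0,\dots,i_0+d$ in which $i_0$ is a multiple of $d$.

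\medskip
\noindent\emph{Step 1: exceptional cubes.} We discard $q$ in each of the following cases.
\begin{enumerate}[(a)]
\item For some $i$, the distance from $q$ to $\partial Q_i$ is at most $3\rho_i/K$.
\item For some $i<i'$, the inequality $\mathsf G_{Q_{i'}}\le K\mathsf G_{Q_i}$ fails.
\item For some $i$, $\int_{Q_i}|P(\partial)f|^2>R^{-4}e(Q_i)$.
\item Case (b) does not occur, but for some block and some $i_0\le i<i_0+d$ the cube $Q_{i+1}$ belongs to the family $\mathcal F$ of Lemma~\ref{lem:step}. Here $Q=Q_i$, $\mathcal I=\mathcal I(Q_{i_0})$, $t=\rho_{i_0+d}^{-4}/K$, and $j\le n$ is arbitrary.
\end{enumerate}
For a suitable shift,
\begin{equation}\label{eq:discard}
\sum_{q\text{ discarded}}e(q^*)\lesssim K^{-1}e(B_{3nR})+R^4\int_{B_{3nR}}|P(\partial)f|^2 .
\end{equation}
For (a), this follows by averaging over the shift. If (a) does not occur, then $q^*$ and $Q_{i+1}$ lie in $Q_i$, at distance at least $\rho_i/K$ from its boundary. So in the other cases it suffices to bound the energy of the offending ancestors. For (b), the form $\mathsf G_{Q_i}$ is the $e$-weighted average of the forms of its descendants in generation $i'$. Hence $\mathrm{tr}(\mathsf G_{Q_i}^{-1}\mathsf G_{Q_{i'}})$, computed modulo $\ker\mathsf G_{Q_i}$, has average at most $\dim\mathcal P$, and Markov's inequality applies. Case (c) is immediate. Case (d) is Lemma~\ref{lem:step}, whose hypothesis holds because (b) does not occur.

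\medskip
\noindent\emph{Step 2: a stable block.} Suppose that $q$ is not discarded. Consider a block, with top cube $Q:=Q_{i_0}$ of side $\rho$ and bottom cube $Q_*:=Q_{i_0+d}$ of side $s=\rho^{2^{-d}}$. On unit vectors of $\mathcal I:=\mathcal I(Q)$ we have $\mathsf G_{Q_*}\le K\rho^{-2}\le s^{-4}$. Hence $\dim\mathcal I(Q_*)\ge\dim\mathcal I$. There are $\dim\mathcal P+1$ blocks, so equality holds for one of them, which we fix. We claim that
\begin{equation}\label{eq:gap}
|S|\lesssim1,\quad\mathsf G_{Q_*}(S)\lesssim s^{-4}\qquad\Longrightarrow\qquad\dist(S,\mathcal I)\lesssim s^{-1}.
\end{equation}
Indeed, if $S\notin\mathcal I$, then $\mathsf G_{Q_*}^{1/2}\lesssim s^{-2}/\dist(S,\mathcal I)$ on the unit sphere of $\mathcal I+\R S$. This space has dimension larger than $\dim\mathcal I(Q_*)$, so it contains a unit vector at which $\mathsf G_{Q_*}^{1/2}>s^{-1}$.

\medskip
\noindent\emph{Step 3: concentration forces degeneracy.} Suppose in addition that $q\in\mathcal C_j$, with $j\in\{\ell,\ell+1\}$. Let $\mathsf M$ be the tensor associated with $\mathcal I$. For every cube $Q'$ and every $w\in\R^n$,
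\begin{equation}\label{eq:MG}
w\cdot\mathsf M(Q')w=e(Q')\sum_S\mathsf G_{Q'}(\partial_wS).
\end{equation}
Assume that $\lambda_j(\mathsf M(Q_*))\ge s^{-4}e(Q_*)$. Since (b) does not occur, \eqref{eq:MG} gives $\lambda_j(\mathsf M(Q_i))\ge K^{-1}s^{-4}e(Q_i)$ throughout the block. Since (d) does not occur,
\[
e(q^*)\le e(Q_*)\le(K^3s^4)^{jd}(s/\rho)^je(Q)\le s^{7nd}\rho^{-j}e(Q)\le\rho^{\eta-j}e(Q).
\]
This contradicts $q\in\mathcal C_j$.

Hence there is a subspace $W\subset\R^n$ of dimension $n-j+1$ such that $\mathsf G_{Q_*}(\partial_wS)\le s^{-4}$ for all unit vectors $w\in W$ and $S\in\mathcal I$. By \eqref{eq:gap}, each such $\partial_wS$ is within $C/s$ of $\mathcal I$. So is each component of $P$, since (c) does not occur. By induction, the same holds for all iterated derivatives $\partial_W^\ba P$ along an orthonormal basis of $W$. Therefore
\begin{equation}\label{eq:degenerate}
\sum_{|\ba|\le k}\int_{Q_*}|(\partial_W^\ba P)(D)f|^2\lesssim s^{-2}e(Q_*).
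\end{equation}

\medskip
\noindent\emph{Step 4: admissibility.} Let $j=\ell$. Then $P$ does not vanish on $W$, so some $\partial_W^\ba P$ with $|\ba|=k$ is a nonzero constant. Its size is $\gtrsim1$, by compactness of $\K$ and of the Grassmannian. Thus \eqref{eq:degenerate} gives
\begin{equation}\label{eq:caseone}
\int_{Q_*}|f|^2\lesssim s^{-2}e(Q_*).
\end{equation}

Now let $j=\ell+1$, so that $\pi:=W^\perp$ is an $\ell$-plane. By admissibility, homogeneity and compactness,
\[
|\xi'|^k\lesssim\sup\{|P(\xi'+w)|:w\in W,\ |w|\le|\xi'|\}\qquad\text{for }\xi'\in\pi .
\]
Taylor's formula then gives $|\pi\xi|^k\lesssim\sum_\ba|\xi|^{|\ba|}|\partial_W^\ba P(\xi)|$ for all $\xi$. Let $g:=\chi f$, where $\chi\in C_c^\infty(Q_*)$ equals $1$ at distance at least $s/K$ from $\partial Q_*$, and $|\nabla^i\chi|\lesssim(K/s)^i\le K^{-i}$. By \eqref{eq:degenerate},
\[
\sum_\ba\|(\partial_W^\ba P)(D)g\|_2^2\lesssim K^{-2}e(Q_*),\qquad\|g\|_{H^2}^2\lesssim e(Q_*).
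\]
Split the frequency space into $\{|\xi|>\Lambda\}$, $\{|\pi\xi|<\Lambda^{-1}\}$ and the rest, with $\Lambda:=K^{1/(2k+1)}$. Plancherel's theorem yields
\begin{equation}\label{eq:casetwo}
\int|\nabla_\pi g|^2\lesssim(\Lambda^{-2}+\Lambda^{4k}K^{-2})\,e(Q_*)\lesssim K^{-2/(2k+1)}e(Q_*).
\end{equation}
Moreover $g=f$ on $q^*$ for every cube $q\subset Q_*$ that was not discarded.

Finally, sum \eqref{eq:caseone} and \eqref{eq:casetwo} over the distinct cubes $Q_*$, which belong to boundedly many generations, and add \eqref{eq:discard}. Since $K$ is a fixed power of $R$, this proves the theorem.\qed

\begin{thebibliography}{ADHR19}

\bibitem[AR20]{AR} A.~Arroyo-Rabasa, \emph{An elementary approach to the dimension of measures satisfying a first-order linear PDE constraint}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem[ADHR19]{ADHR} A.~Arroyo-Rabasa, G.~De Philippis, J.~Hirsch and F.~Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. \textbf{29} (2019), 639--658.

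\bibitem[AW22]{AW} R.~Ayoush and M.~Wojciechowski, \emph{On dimension and regularity of vector-valued measures under Fourier analytic constraints}, Illinois J. Math. \textbf{66} (2022).

\bibitem[AT15]{AT} J.~Azzam and X.~Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. \textbf{25} (2015), 1371--1412.

\bibitem[BG11]{BG} J.~Bourgain and L.~Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem[DS91]{DS} G.~David and S.~Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque \textbf{193} (1991).

\bibitem[DN26]{DN} G.~Del Nin, \emph{Boundary rectifiability and compactness of integral currents via $BV$ functions}, arXiv:2606.11185.

\bibitem[DR16]{DR} G.~De Philippis and F.~Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.

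\bibitem[FF60]{FF} H.~Federer and W.~H.~Fleming, \emph{Normal and integral currents}, Ann. of Math. \textbf{72} (1960), 458--520.

\bibitem[H\"or83]{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators II}, Springer, 1983.

\bibitem[LN26]{LN} P.~Lahti and Q.-H.~Nguyen, \emph{Functions of bounded variation are not dense in the strong BD norm}, arXiv:2610.21343.

\bibitem[Rai18]{Raita} B.~Rai\c t\u a, \emph{$L^1$-estimates and $\mathbb A$-weakly differentiable functions}, Technical Report OxPDE-18/01, University of Oxford, 2018.

\bibitem[Ser18]{Serre} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

\bibitem[Sto23]{Stolyarov} D.~Stolyarov, \emph{Dimension estimates for vectorial measures with restricted spectrum}, J. Funct. Anal. \textbf{284} (2023).

\bibitem[Tol09]{Tolsa} X.~Tolsa, \emph{Uniform rectifiability, Calder\'on--Zygmund operators with odd kernel, and quasiorthogonality}, Proc. Lond. Math. Soc. \textbf{98} (2009), 393--426.

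\end{thebibliography}

\end{document}
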